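\documentclass[reqno,11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\tN}{\widetilde{N}}
\newcommand{\tA}{\widetilde{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fix}{\mathrm{fix}}
\newcommand{\mov}{\mathrm{mov}}

\title{A quantitative multidimensional Szemer\'edi theorem in the primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Dense sets of $d$-tuples of primes are known to contain constellations of
every shape. We show that any bound for the corresponding theorem in
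$\mathbb{Z}^d$ carries over to the primes at the cost of one logarithm. A
density that forces a given shape in $\{1,\dots,m\}^d$ also forces it, after
multiplication by $1+o(1)$, in the $d$-tuples of primes up to $N$, as soon as
$N\ge\exp(m^C)$.
\end{abstract}

\maketitle

Write $[N]:=\{1,\dots,N\}$, and let $\cP_N$ be the set of primes in $[N]$. A
\emph{constellation} of shape $F=\{v_1,\dots,v_k\}\subseteq\ZZ^d$ is a set
$a+tF$ with $a\in\ZZ^d$ and $t$ a positive integer. A set containing no such
constellation is \emph{$F$-free}. Let $\alpha_F(m)$ be the largest density of
an $F$-free subset of $[m]^d$, and let $\rho_F(N)$ be the largest relative
density of an $F$-free subset of $\cP_N^d$.

Furstenberg and Katznelson \cite{FK} proved that $\alpha_F(m)\to0$. Green and
Tao \cite{GT08} proved that $\rho_F(N)\to0$ when $d=1$, and Tao \cite{Tao}
conjectured the same for all $d$. His conjecture was proved by Cook, Magyar,
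and Titichetrakun \cite{CMT}, by Tao and Ziegler \cite{TZ}, and by Fox and
Zhao \cite{FZ}. The last two proofs give no rate of decay. The first develops
hypergraph regularity with weights. Its authors note that it yields bounds of
iterated tower type, but it does not profit from better bounds on $\alpha_F$.
We prove that every bound on $\alpha_F$ transfers.

\begin{theorem}\label{thm:main}
For all $d\ge1$ and $k\ge2$ there is a constant $C=C(d,k)$ such that, for
every $k$-element set $F\subseteq\ZZ^d$ and all integers $m\ge2$ and
$N\ge\exp(m^C)$,
\[
\rho_F(N)\le\Bigl(1+\frac Cm\Bigr)\alpha_F(m).
\]
\end{theorem}

A lower bound comes from intersecting $\cP_N^d$ with a random translate of an
$F$-free subset of $[N^2]^d$. Together the two bounds give
\[
(1-o(1))\,\alpha_F(N^2)\le\rho_F(N)\le
(1+o(1))\,\alpha_F\bigl(\lfloor(\log N)^{1/C}\rfloor\bigr).
\]
In particular, the bounds that hypergraph regularity gives in $\ZZ^d$
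\cite{Gow07,RNSSK} hold in the primes with one more exponential. Also, a
shape admits a bound by a finitely iterated logarithm in the primes if and
only if it admits one in the integers.

The closest earlier results concern $d=1$. Improving on Rimani\'c and Wolf
\cite{RW}, Ter\"av\"ainen and Wang \cite{TW} obtained
$\rho_F(N)=O(\exp(-(\log\log\log N)^c))$ for arithmetic progressions. This
is also what Theorem~\ref{thm:main} gives when combined with the bound of
Leng, Sah, and Sawhney \cite{LSS2}.

We need one deep fact about the von Mangoldt function $\Lambda$. The first
estimate below is \cite[Prop.~4.6]{MTW}, which rests on \cite{Leng,LSS1}, and
the second is \cite[Thm.~2.5]{TT}. The character accounts for a possible
Siegel zero. For the Gowers norms, the box norms, and the
Gowers--Cauchy--Schwarz inequality, see \cite[App.~B]{GT10}.

\begin{theorem}[Gowers uniformity of the primes \cite{Leng,MTW,TT}]
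\label{thm:unif}
Let $Q:=\exp((\log N)^{1/10})$ and
$\Lambda_Q(n):=\prod_{p\le Q}\frac{p}{p-1}1_{p\nmid n}$. For each $s\ge2$
there is $c>0$ such that the following holds for large $N$. There are
$\kappa\in[0,1]$ and a real Dirichlet character $\chi$ of modulus $q\le Q$
(or else $\chi=0$ and $q=1$) with
\begin{align*}
\bigl\|\Lambda(n)-(1-\chi(n)n^{-\kappa})\Lambda_Q(n)\bigr\|_{U^s[N]}
&=O_s\bigl(\exp(-(\log N)^c)\bigr),\\
\bigl\|\chi(n)n^{-\kappa}\Lambda_Q(n)\bigr\|_{U^s[N]}&=O_s(q^{-c}).
\end{align*}
\end{theorem}

Here is an outline of the argument. Following Varnavides \cite{Va}, Fox and
Zhao restrict a set $A\subseteq\cP_N^d$ to a random grid $a+r[m]^d$ all of
whose coordinates are prime. This needs $m$-term progressions of primes,
which are out of reach when $m$ is a power of $\log N$. We ask for the
coordinates of only one constellation in the grid to be prime at a time,
while the other coordinates are merely free of small prime factors. Each
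constellation then comes with its own measure, and these measures have to be
reconciled.

To do so, we replace the bit $1_A$ at each grid point by the best choice
against a random sample of constellations through that point. A sampled point
may share coordinates with the grid point, but it is tied to the grid only
through a line. Next we replace the data attached to lines by data attached
to planes, and so on. After a bounded number of rounds, each of polynomial
cost in $m$, no data is tied to any coordinate of the grid. A Gowers norm of
bounded order then shows that all the measures give the same statistics, and
our choices form a random subset of $[m]^d$ to which the definition of
$\alpha_F(m)$ applies.

\begin{remarks}
One would like to prove $\rho_F(N)=O(\alpha_F(N^c))$, and we have not been
able to. Up to the exponent, Theorem~\ref{thm:main} is the limit of sampling
from such grids. Indeed, if no term of an $m$-term progression in $[N]$ has a
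prime factor $p\le m$, then every such $p$ divides the common difference, so
$m\le(1+o(1))\log N$. When $\alpha_F$ decays faster than every power of the
logarithm, the trivial bound $\rho_F(N)=O((\log N)^d\alpha_F(N))$ is better
than ours. This is so for corners in the plane \cite{JLLOS} and, according to
the preprint \cite{OAI}, for arithmetic progressions. Nothing of that
strength is known for general $F$.

Several ingredients have precedents. Compatible measures indexed by sets of
prime coordinates appear in \cite{TZ}, and families of linear forms are
repeatedly enlarged by new parameters in \cite{CMT}. Replacing functions one
at a time is in the spirit of densification \cite{CFZ} and of the dense model
theorem \cite{Gow10,RTTV}. Optimizing against a random sample is a standard
device for dense constraint satisfaction problems \cite{AKK}.
\end{remarks}

From now on $A\subseteq\cP_N^d$ is $F$-free and $|A|=\delta|\cP_N|^d$. We
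choose a large integer $s$, then a small $\eta>0$, and finally a large $C$,
all in terms of $d$ and $k$. Implied constants depend only on $d$ and $k$,
and not on the choice of $C$. Set
\[
\eps:=m^{-d-1},\qquad L:=\lfloor(\log N)^\eta\rfloor,\qquad
z:=\exp(L^4),\qquad H:=\lceil\sqrt N\rceil.
\]
Thus $N$ is large, and $L$ exceeds every quantity $m^{O(1)}$ that we meet. As
$\alpha_F(m)\ge m^{-d}$, it is enough to prove that
\begin{equation}\label{eq:goal}
\delta\le\alpha_F(m)+O(\eps).
\end{equation}

We start with a version of the $W$-trick. Given $W$, define for $n\in\ZZ$
\[
\beta(n):=\prod_{p\le z,\ p\nmid W}\frac p{p-1}1_{p\nmid n},\qquad
\lambda(n):=\prod_{z<p\le Q,\ p\nmid W}\frac p{p-1}1_{p\nmid n}.
\]
Given a prime $\tN$ and $b\in\ZZ^d$, identify $G:=\ZZ/\tN\ZZ$ with
$\{0,\dots,\tN-1\}$. For $n\in G$ put $\beta_j(n):=\beta(Wn+b_j)$ and
$\lambda_j(n):=\lambda(Wn+b_j)$.

\begin{lemma}\label{lem:W}
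There are a positive integer $W$ divisible by all primes up to $L^5$, a prime
$\tN=N^{1-o(1)}$, a vector $b\in\ZZ^d$, functions
$\nu_1,\dots,\nu_d\colon G\to[0,\log^2N]$, and a set $\tA\subseteq G^d$ with
the following properties. Every coordinate of a point of $\tA$ is less than
$(1-\eps)\tN$, we have $W\tA+b\subseteq A$, and
\[
\|\nu_j-\beta_j\lambda_j\|_{U^s(G)}\le\exp(-L^{10}),\qquad
\EE_{n\in G^d}1_{\tA}(n)\prod_{j\in[d]}\nu_j(n_j)\ge\delta-O(\eps).
\]
\end{lemma}

We shall average over vectors of parameters
$x=(a_1,\dots,a_d,r,\dots)\in G^n$. A \emph{form} is a linear form $\psi$
equal to some $a_j$ plus an integer combination of parameters other than
$a_1,\dots,a_d$. For this $j$ we write $\nu_\psi(x):=\nu_j(\psi(x))$, and
likewise $\beta_\psi$ and $\lambda_\psi$. If $\Gamma$ is a subspace of
$\QQ^n$, a function on $G^n$ is \emph{$\Gamma$-invariant} if it is invariant
under translation by $\Gamma\cap\ZZ^n$. A function $f\colon G^n\to[0,1]$ is
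\emph{slow} if $\EE_x|f(x+h)-f(x)|\le N^{-1/4}$ for all $h\in[H]^n$.

A collection of forms and subspaces is \emph{small} if $n$ and the size of
the collection are $m^{O(1)}$, while the coefficients of the forms, and the
entries of a basis of each lattice $\Gamma\cap\ZZ^n$, are at most
$\exp(m^{O(1)})$ in absolute value. By Cramer's rule and basis reduction,
kernels, intersections, and preimages formed from small data are small. We
use only a bounded number of rounds of such operations.

\begin{lemma}[Pseudorandomness]\label{lem:pr}
Let $\Psi$ be a small set of forms.
\begin{enumerate}
\item[(a)] If $f$ is slow, then
$\EE f\prod_{\psi\in\Psi}\beta_\psi=\EE f+O(1/L)$.
\item[(b)] Let $\psi_0\in\Psi$, and let $\Gamma_1,\dots,\Gamma_s$ be small
subspaces, none contained in $\ker\psi_0$. If $g_i$ is $\Gamma_i$-invariant
for each $i$ and $\prod_i\|g_i\|_\infty\le e^{L^2}$, then
\[
\Bigl|\EE\,(\nu_{\psi_0}-\beta_{\psi_0})\,g_1\cdots g_s
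\prod_{\psi\in\Psi\setminus\{\psi_0\}}\beta_\psi\Bigr|\le e^{-L^3}.
\]
\end{enumerate}
\end{lemma}

Both lemmas are proved at the end of the paper. We first draw two
consequences of Lemma~\ref{lem:pr}.

A \emph{weight} $w$ is a product, over a small set of distinct forms $\psi$,
of factors $\nu_\psi$ or $\beta_\psi$. The forms with a factor $\nu_\psi$ are
its \emph{prime forms}. The weight has \emph{depth} at most $t$ if its prime
forms can be ordered so that the predecessors of each one split into at most
$t$ classes, none of which has that form in its span. If $w$ has depth less
than $s$, and $f$ is slow and does not depend on $a$, then
\begin{equation}\label{eq:mean}
\EE fw=\EE f+O(1/L).
\end{equation}
To see this, use Lemma~\ref{lem:pr}(b) to turn the factors $\nu_\psi$ into
$\beta_\psi$, from last to first. The $g_i$ are $f$ and the products of the
$\nu$-factors in each class, each product being invariant under the common
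kernel of its class. Then apply Lemma~\ref{lem:pr}(a).

With respect to a small subspace $\Gamma$, a weight factors as
$w=w^{\fix}w^{\mov}$, where $w^{\fix}$ collects the forms that vanish on
$\Gamma$. By a \emph{block} $h\in\Gamma$ we mean a new tuple of parameters,
regarded as coordinates in a small basis of $\Gamma\cap\ZZ^n$. Given a weight
$w$ and $m^{O(1)}$ weights $w_\xi$, each factored with respect to a subspace
$\Gamma_\xi$, take blocks $h_\xi\in\Gamma_\xi$ and put
\[
w^+(x,h):=w(x)\prod_\xi w_\xi^{\mov}(x+h_\xi),\qquad
u(x):=\prod_\xi\EE_{h_\xi}w_\xi^{\mov}(x+h_\xi).
\]
If $w$ and all $w_\xi$ have depth at most $t$, then $w^+$ is a weight of
depth at most $t+1$. Indeed, list its prime forms factor by factor. For a
form involving $h_\xi$, the predecessors not involving $h_\xi$ make up one
extra class. The same holds if every $\xi$ is used twice. So when $t\le s-2$,
equation \eqref{eq:mean} gives $\EE wu^i=1+O(1/L)$ for $i=0,1,2$, and
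Cauchy--Schwarz gives
\begin{equation}\label{eq:copy}
\EE\,w\,|u-1|=O(L^{-1/2}).
\end{equation}

We now describe the objects to be modified in each round. A \emph{label} $X$
consists of a finite set $\Sigma_X$, a subspace $\Gamma_X$, and a
$\Gamma_X$-invariant map from $G^n$ to probability distributions on
$\Sigma_X$. Given $x$, the values of different labels are always drawn
independently. Several labels can be \emph{bundled} into one by taking the
tuple of their values and the intersection of their subspaces.

Let $\cS$ consist of the singletons and the constellations of shape $F$ in
$[m]^d$, so that $|\cS|\le m^{d+1}$. The \emph{$i$-th point} of $y+tF$ is
$y+tv_i$, where $t=0$ for a singleton. Define the sets of forms
\[
B:=\{a_j+ir:j\in[d],\ i\in[m]\},\qquad
B_S:=\{a_j+y_jr:j\in[d],\ y\in S\}.
\]
A \emph{flat} is a nonempty affine subspace of $\QQ^d$. A \emph{system}
consists of the following data.
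\begin{itemize}
\item A partition of the parameters other than $a,r$ into blocks. Each block
has a flat as its \emph{owner}.
\item A set of \emph{types}. Each type $\tau$ has a subspace
$U_\tau\subseteq\QQ^d$ and one label on each of the distinct flats
$y+U_\tau$ with $y\in[m]^d$. Its \emph{dimension} is $\dim U_\tau$. Types of
dimension $d$, and their labels, are called \emph{global}.
\item A weight $w_*$ with no form in $B$. It determines the weights
\[
w_S:=w_*\prod_{\psi\in B_S}\nu_\psi\prod_{\psi\in B\setminus B_S}\beta_\psi
\qquad(S\in\cS\cup\{\emptyset\}).
\]
\item For each $S\in\cS$, a \emph{score} $T_S\in[-1,1]$, which is a function
of the values of the labels whose flats meet $S$.
\end{itemize}
We require the forms and the subspaces $\Gamma_X$ to be small, each
$\log|\Sigma_X|$ to be $m^{O(1)}$, and the following conditions to hold.
\begin{enumerate}
\item[(S1)] If $X$ is a label on $V$ and $y\in V$, then $\Gamma_X$ contains a
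vector with $(a,r)=(-y,1)$.
\item[(S2)] If $X$ is a label on $V$, then $\Gamma_X$ contains the coordinate
subspace of every block whose owner is not contained in $V$.
\item[(S3)] Every prime form of $w_*$ vanishes on $\Gamma_X$ for some global
label $X$.
\item[(S4)] $\sum_{S\in\cS}T_S\le0$ for every assignment of values to the
labels.
\end{enumerate}
The \emph{depth} of the system is the largest depth of a $w_S$. Its
\emph{value} is $\sum_{S\in\cS}\EE\,w_ST_S$, where we average over $x$ and
over the values of the labels. The next lemma, which carries out one round,
is the heart of the proof.

\begin{lemma}\label{lem:elim}
Consider a system of depth at most $t\le s-2$ with $\ell$ types, not all
global. Let $\tau_0$ be a type of least dimension. Then there is a system of
depth at most $t+1$ whose value is at least the old value minus $O(\eps^2)$.
Its types are the old types other than $\tau_0$, together with at most
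$k^2\ell+dk$ new types, each of larger dimension than $\tau_0$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main} (assuming
Lemmas~\ref{lem:W}--\ref{lem:elim})]
We begin with the parameters $(a,r,r')$, where the block $r'$ is owned by
$\QQ^d$, and with $w_*=1$. There is one type of dimension $0$. Its label on
$\{y\}$ is $X_y:=1_{\tA}(a+ry)$, with subspace $\{a+ry=0\}$. Put $M:=3m/\eps$
and $Z(n):=\lfloor Mn/\tN\rfloor$ for $n\in G$. There are two global labels,
$Z(r')$ and $Z(r+r')$, with subspaces $\{r'=0\}$ and $\{r+r'=0\}$. Let $E$ be
the event that $Z(r+r')\equiv Z(r')+2\pmod M$. Then $\PP(E)\ge1/(2M)$, and on
$E$ we have $0<mr<\eps\tN$. The scores are
\[
T_{\{y\}}:=1_E\,(X_y-\alpha_F(m)),\qquad
T_S:=-1_E\prod_{y\in S}X_y\quad(|S|=k).
\]
Conditions (S1)--(S3) are clear. Condition (S4) holds because any subset of
$[m]^d$ becomes $F$-free after we delete one point from each of its
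constellations. The depth is at most $dk$.

If $|S|=k$, then $T_S$ vanishes at every $x$. Otherwise $E$ holds and there
are $n_y\in\tA$, for $y\in S$, with $n_y-n_{y'}\equiv r(y-y')\pmod{\tN}$. In
each coordinate the two sides are less than $(1-\eps)\tN$ and $\eps\tN$ in
absolute value, so they are equal. The points $Wn_y+b$ then form a
constellation in $A$, which is impossible.

If $S=\{y\}$, factor $w_S$ with respect to $\Gamma=\{a+ry=0\}$, so that
$w_S^{\fix}=\prod_j\nu_j(a_j+ry_j)$. Let
$u(x):=\EE_{h\in\Gamma}(1_Ew_S^{\mov})(x+h)$. The functions $1_E(x+h)$ and
$1_E(x+h)1_E(x+h')$ are slow, so \eqref{eq:mean} gives
$\EE w_S^{\fix}u^i=\PP(E)^i+O(1/L)$ for $i=0,1,2$. By Cauchy--Schwarz and
Lemma~\ref{lem:W},
\[
\EE\,w_ST_S=\EE\,w_S^{\fix}u\,(X_y-\alpha_F(m))
\ge\PP(E)\bigl(\delta-\alpha_F(m)-O(\eps)\bigr).
\]
There are $m^d$ singletons, and $m^d\PP(E)\ge\eps/6$. Hence \eqref{eq:goal}
follows once we show that the value of this system is at most $O(\eps^2)$.

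Apply Lemma~\ref{lem:elim} repeatedly to remove the types of dimension $0$,
then those of dimension $1$, and so on, until all types are global. The
number of rounds, the number of types, and the depth stay bounded in terms of
$d$ and $k$ alone. We choose $s$ to exceed these bounds by $dk+2$. The total
loss in value is $O(\eps^2)$.

In the final system, the expectation of $T_S$ given $x$ is
\[
\sum_{\sigma}T_S(\sigma)\prod_X\PP(X=\sigma_X\mid x),
\]
a sum of at most $e^L$ terms. Using (S3), attach each $\nu$-factor of $w_*$
to a factor $\PP(X=\sigma_X\mid x)$ so that the product remains
$\Gamma_X$-invariant. Every label is global, so by (S1) no form in $B$
vanishes on any $\Gamma_X$. Lemma~\ref{lem:pr}(b) therefore lets us replace
$\nu_\psi$ by $\beta_\psi$ for each $\psi\in B_S$ in turn, with each
remaining $\nu$-factor from $B_S$ serving as a separate $g_i$. This changes
$w_S$ into $w_\emptyset$. The final value is thus
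$\EE\,w_\emptyset\sum_ST_S+O(1/L)$, which is at most $O(\eps^2)$ by (S4).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:elim}]
Write $X_V$ for the label of type $\tau_0$ on a flat $V$, and $\Sigma_V$ and
$\Gamma_V$ for its set of values and its subspace. If $S$ meets $V$, factor
\[
w_S=w_V^{\fix}\,w_{V,S}^{\mov}
\]
with respect to $\Gamma_V$. The first factor does not depend on $S$. Indeed,
if $a_j+ir$ vanishes on $\Gamma_V$ and $y\in S\cap V$, then $i=y_j$ by (S1),
so this form belongs to $B_S$.

Let $K=m^{O(1)}$ be a sufficiently large integer. For each triple
$\xi=(V,S,l)$ with $S$ meeting $V$ and $l\in[K]$, take a block
$h_\xi\in\Gamma_V$ owned by $V$. Given $x$, the \emph{ideal law} makes these
blocks independent, with $h_\xi$ distributed in proportion to
$w_{V,S}^{\mov}(x+h_\xi)$, or uniformly if this function is zero. The
resulting law of $x+h_\xi$ is a $\Gamma_V$-invariant function of $x$. The
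\emph{copy} $Y_\xi$ of a label $Y$ is $Y$ evaluated at $x+h_\xi$. Its
subspace is $\{(x,h):x+h_\xi\in\Gamma_Y\}$.

\smallskip
\emph{Step 1: replacing the labels.} Treat the flats $V$ one after another.
For each $\xi=(V,S,l)$, make copies $Y_\xi$ of all the current labels
$Y\ne X_V$ whose flats meet $S$. For $\sigma\in\Sigma_V$ put
\[
\widehat R(\sigma):=\frac1K\sum_{\xi=(V,S,l)}T_S\bigl(\sigma,(Y_\xi)_Y\bigr),
\]
where $\sigma$ takes the place of $X_V$ and the sum is over $S$ and $l$. Let
$\sigma_V$ maximize $\widehat R$, with ties broken by a fixed rule. Replace
$X_V$ by the label $X_V'$ whose distribution at $x$ is that of $\sigma_V$
under the ideal law. This is a label in the \emph{old} parameters, with the
same $\Sigma_V$ and $\Gamma_V$. When later flats are treated, it is copied as
a single label, without the samples that define it. This keeps the cost
polynomial.

Let $R(x,\sigma)$ be the mean of $\widehat R(\sigma)$ under the ideal law.
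Suppose any label $X$ with values in $\Sigma_V$ and subspace $\Gamma_V$
stands in place of $X_V$. Average over translates of $x$ along $\Gamma_V$,
and apply \eqref{eq:copy} with $w=w_V^{\fix}$ and one block. This gives
\[
\sum_{S:\,S\cap V\ne\emptyset}\EE\,w_ST_S
=\EE\,w_V^{\fix}(x)R(x,X)+O(|\cS|L^{-1/2}).
\]
For each $x$, Hoeffding's inequality and a union bound give
\[
\EE\max_\sigma|\widehat R(\sigma)-R(x,\sigma)|\le\Delta,\qquad
\Delta=O\Bigl(|\cS|\sqrt{\log(2|\Sigma_V|)/K}\Bigr).
\]
Hence the mean of $R(x,X_V')$ given $x$ is at least
$\max_\sigma R(x,\sigma)-2\Delta$. Since $\EE w_V^{\fix}\le2$, the
replacement lowers the value by at most $O(\Delta+|\cS|L^{-1/2})$. There are
at most $m^d$ flats, so the total loss is $O(\eps^2)$ for a suitable $K$.

\smallskip
\emph{Step 2: the new system.} Adjoin all the blocks $h_\xi$ to the
parameters, and multiply $w_*$ by $\prod_\xi w_{V,S}^{\mov}(x+h_\xi)$. The
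depth is now at most $t+1$. Discard the labels of type $\tau_0$, keep the
other labels and all the copies, and substitute $\sigma_V$ for $X_V$ in every
score. The same function $\sigma_V$ is used in all scores, so (S4) persists.

Under the ideal law and given $x$, the values $\sigma_V$ are independent of
each other and of the old labels, and they are distributed as the $X_V'$. So
if the blocks followed the ideal law, the value would be the one reached in
Step~1. The new weight for $S$ is in fact $w_S(x)u(x)$ times the density of
the ideal law, with $u$ as in \eqref{eq:copy}. The value therefore changes by
only $O(|\cS|L^{-1/2})$.

It remains to organize the copies into types. Let $\xi=(V,S,l)$, and let
$Y_\xi$ be a copy of a label $Y$ of type $\tau$ on a flat $V'$. If $V'=V$,
then $\tau\ne\tau_0$, and we bundle $Y_\xi$ with $Y$. If $V'\ne V$, then
$V'\not\subseteq V$ because $\tau_0$ has least dimension. So the affine hull
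$V''$ of $V\cup V'$ is larger than $V$. Let $i$ and $i'$ be least such that
the $i$-th point of $S$ lies in $V$ and the $i'$-th lies in $V'$. Then $V''$
is a translate of
\[
U_{\tau_0}+U_\tau+\QQ(v_i-v_{i'}).
\]
For each triple $(\tau,i,i')$ that occurs, create a type with this subspace.
Its label on a flat $V''$ is the bundle of all copies with this triple and
this hull, or a constant with full subspace if there are none. Now $\sigma_V$
depends only on labels whose flats contain $V$. So each new score $T_S$
depends only on labels whose flats meet $S$.

To secure (S3), consider a new prime form $\psi(x+h_\xi)$. If $\psi$ is a
prime form of the old $w_*$, then it vanishes on $\Gamma_Y$ for a global $Y$.
The new form then vanishes on the subspace of the global bundle containing
$Y_\xi$. Otherwise $\psi=a_j+y_jr$, where $y$ is the $i$-th point of $S$ for
some $i$. For each pair $(i,j)$, add a global type with a constant label,
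whose subspace is the common kernel of the new forms arising in this way.
There is at most one such form for each $\xi$, and it involves $h_\xi$. So
every vector of old parameters extends to a vector in this kernel, and these
$dk$ labels satisfy (S1). Condition (S2) is vacuous for them. All the new
data are small, and each bundle has $m^{O(1)}$ members.

\smallskip
\emph{Step 3: conditions \textup{(S1)} and \textup{(S2)}.} The subspace of an
old label $Y$, with any copies bundled to it, contains $\Gamma_Y\times\{0\}$.
It also contains every new block not owned by the flat of $Y$. So both
conditions persist. A new bundle on $V''$ satisfies (S2) because, for each of
its members $Y_\xi$, both the flat of $Y$ and the owner of $h_\xi$ lie in
$V''$.

Finally we prove (S1) for such a bundle. Fix $y\in V''$. Consider a pair
$(V,V')$ arising from one of its members, and let $\Gamma'_{V'}$ be the
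subspace of the type $\tau$ label on $V'$. The point $y$ is an affine
combination of points of $V\cup V'$. So by (S1) in the old system,
$\Gamma_V+\Gamma'_{V'}$ contains a vector $\gamma_{V,V'}$ with
$(a,r)=(-y,1)$. By (S2), this sum also contains every old block whose owner
is not contained in $V\cap V'$.

The flats $V$ are translates of one another, and so are the flats $V'$. Hence
different pairs have disjoint intersections $V\cap V'$, and no owner is
contained in two of these intersections. We can therefore choose one vector
$\gamma$ with $(a,r)=(-y,1)$ that agrees with each $\gamma_{V,V'}$ on the
blocks whose owners are contained in $V\cap V'$. Then
$\gamma\in\Gamma_V+\Gamma'_{V'}$ for all the pairs at once. For each member
$Y_\xi$ of the bundle, pick $h_\xi\in\Gamma_V$ with
$\gamma+h_\xi\in\Gamma'_{V'}$. These choices do not conflict, since $\xi$,
$\tau$, and $i'$ determine $Y$. Setting the other new blocks to zero gives
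the vector required by (S1).
\end{proof}

The two arithmetic lemmas use Brun's pure sieve, in the following form. Put
$J:=L^4$. Given events $E_p$ indexed by a set $\cQ$ of primes up to $Q$, write
$E_D:=\bigcap_{p\mid D}E_p$ when $D$ is a product of $\omega(D)$ distinct
primes from $\cQ$. The Bonferroni inequalities give
\begin{equation}\label{eq:bonf}
\prod_{p\in\cQ}(1-1_{E_p})=\sum_{\omega(D)<J}(-1)^{\omega(D)}1_{E_D}
+O\Bigl(\sum_{\omega(D)=J}1_{E_D}\Bigr).
\end{equation}
Every $D$ here is at most $Q^J=N^{o(1)}$. Suppose $h$ is uniform in a box of
dimension at most $L$ with sides of length at least $H$. Suppose $E_p$ is the
event that $p$ divides one of at most $L$ integer affine functions of $h$,
each nonconstant modulo $p$. Let $\pi_p\le L/p$ be the probability of $E_p$
when $h$ is uniform modulo $p$. The Chinese remainder theorem gives
$\PP(E_D)=\prod_{p\mid D}\pi_p+O(N^{-1/3})$, and
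\[
\sum_{\omega(D)=J}\ \prod_{p\mid D}\frac Lp\le\frac{L^{2J}}{J!}\le e^{-J}.
\]
Applying \eqref{eq:bonf} to the $E_p$, and also to independent events of
probabilities $\pi_p$, we get
\begin{equation}\label{eq:sieve}
\PP(\text{no }E_p\text{ occurs})=\prod_{p\in\cQ}(1-\pi_p)+O(e^{-J}).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:pr}]
Call $x$ \emph{interior} if $N^{2/3}<\psi(x)<\tN-N^{2/3}$ for all
$\psi\in\Psi$. The other $x$ have density at most $N^{-1/4}$. For $p\le z$
with $p\nmid W$, let $E_p$ be the event that $p$ divides one of the integers
$W\psi(x)+b_j$, where $j$ is the index belonging to $\psi$. Then
$\prod_\psi\beta_\psi$ is the left side of \eqref{eq:bonf} times a constant
that is at most $e^{L^2}$.

(a) Fix an interior $x$ and average over $x+h$ with $h\in[H]^n$. No form
wraps around modulo $\tN$, so \eqref{eq:sieve} gives
\[
\EE_h\prod_{\psi\in\Psi}\beta_\psi(x+h)
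=\prod_{p\le z,\ p\nmid W}\frac{1-\pi_p}{(1-1/p)^{|\Psi|}}+O(e^{L^2-J}).
\]
All primes in this product exceed $L^5$. Two forms are linearly independent
modulo $p$ unless they are congruent modulo $p$. By smallness, at most $L^3$
of the primes make some pair congruent, and each of these contributes a
factor $1+O(L/p)$. For the other primes $\pi_p=|\Psi|/p+O(L^2/p^2)$, and the
factor is $1+O(L^2/p^2)$. The product is therefore $1+O(1/L)$. Since $f$ is
slow, (a) follows. The same averaging shows that
\begin{equation}\label{eq:tails}
\sum_{\omega(D)<J}\PP_x(E_D)\le e^{L^2},\qquad
\sum_{\omega(D)=J}\PP_x(E_D)=O(e^{-J}).
\end{equation}

(b) Choose integer vectors $\gamma_i\in\Gamma_i$ with entries at most $e^L$
in absolute value and $\psi_0(\gamma_i)\ne0$. Then $|\psi_0(\gamma_i)|<z$.
Write
\[
\nu_{\psi_0}-\beta_{\psi_0}=f_1+f_2\beta_{\psi_0},\qquad
f_1:=\nu_{\psi_0}-\beta_{\psi_0}\lambda_{\psi_0},\qquad
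f_2:=\lambda_{\psi_0}-1.
\]
In each of the two resulting averages, expand the product of the
$\beta$-factors by \eqref{eq:bonf}. For $f_1$ the events $E_p$ are defined
with $\Psi\setminus\{\psi_0\}$ in place of $\Psi$. The remainder is
negligible by \eqref{eq:tails}. After rescaling so that $|g_i|\le1$, it is
enough to show that
\begin{equation}\label{eq:enough}
\sum_{\omega(D)<J}\bigl|\EE\,1_{E_D}\,f\,g_1\cdots g_s\bigr|\le e^{-2L^3}
\qquad\text{for }f=f_1,f_2.
\end{equation}

Take $f=f_1$. The event $E_D$ depends only on the residues of the integers
$\psi(x)$ modulo $D$, and $D\le z^J$. The Fourier coefficients of a
progression in $G$ have $\ell^1$ norm $O(\log N)$. So the $\ell^1$ norms of
the Fourier coefficients of the functions $1_{E_D}$ on $G^n$ add up to at
most $z^J\,O(z^J\log N)^L\le\exp(2L^9)$. Put a single character in place of
$1_{E_D}$, and replace $x$ by $x+\sum_ih_i\gamma_i$ with $h\in G^s$. Now $g_i$
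does not depend on $h_i$, and the character factors into functions of single
variables $h_i$. Gowers--Cauchy--Schwarz bounds the average by
$\|\nu_j-\beta_j\lambda_j\|_{U^s(G)}\le\exp(-L^{10})$, where $j$ belongs to
$\psi_0$. This proves \eqref{eq:enough} for $f_1$.

Take $f=f_2$. Replace $x$ by $x+D\sum_ih_i\gamma_i$ with $h\in[H]^s$. For
interior $x$ this leaves $1_{E_D}$ unchanged, and again $g_i$ does not depend
on $h_i$. The average over $h$ is thus at most $1_{E_D}(x)$ times the box norm
of
\[
h\longmapsto\lambda\Bigl(n_0+\sum_iWD\psi_0(\gamma_i)h_i\Bigr)-1
\]
for some integer $n_0$. No prime in the definition of $\lambda$ divides a
coefficient $WD\psi_0(\gamma_i)$. So the $2^s$ affine functions appearing in
the box norm have pairwise independent linear parts modulo each such prime.
By \eqref{eq:sieve}, the product of $\lambda$ over any subset of them has
mean
\[
1+O\bigl(z^{-1}+e^{-J}(\log N)^{2^s}\bigr)=1+O(e^{-J/2}).
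\]
Hence the box norm is $O(\exp(-J/2^{s+1}))$. Summing over $D$ with
\eqref{eq:tails}, and adding $O(N^{-1/5})$ for the points that are not
interior, proves \eqref{eq:enough} for $f_2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:W}]
Apply Theorem~\ref{thm:unif}. If $q>\exp(L^{12})$, replace $\chi$ by $0$ and
$q$ by $1$. The second estimate of the theorem shows that this costs
$O(\exp(-cL^{12}))$ in the first. Put $W:=q\prod_{p\le L^5}p$ and
$\theta:=\exp(-L^{11})$, and let $\Lambda'$ be the restriction of $\Lambda$
to the primes. Prime powers are negligible and $\eta$ is small, so in either
case
\begin{equation}\label{eq:global}
\bigl\|\Lambda'(n)-(1-\chi(n)n^{-\kappa})\Lambda_Q(n)\bigr\|_{U^s[N]}
\le\theta^3/W.
\end{equation}

Choose a prime $\tN$ between $\theta N/W$ and $2\theta N/W$. Cut $(N/L,N]$
into intervals of $W\tN$ integers and a shorter remainder. Cut each full
interval into progressions $\{Wn+b:0\le n<\tN\}$, and keep those with
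$\gcd(b,W)=1$. For these set
\[
f_b(n):=\frac{\phi(W)}W\Lambda'(Wn+b),\qquad c_b:=1-\chi(b)b^{-\kappa}.
\]
Passing from the $U^s[N]$ norm of a function to the $U^s(G)$ norm of its
restriction to such a progression costs a factor $O((N/\tN)\log N)$. To see
this, cut the progression into thirds to avoid wrapping around, and expand
the indicator of each third into linear phases, which preserve the norm. On
the progression we have $1-\chi(n)n^{-\kappa}=c_b+O(L\theta)$ and
$\Lambda_Q=\frac W{\phi(W)}\beta\lambda$. So \eqref{eq:global} yields
\[
\bigl\|f_b(n)-c_b(\beta\lambda)(Wn+b)\bigr\|_{U^s(G)}\le\theta^{1/2}.
\]
Together with \eqref{eq:sieve}, this gives $\EE f_b=c_b+O(L^{-2})$.

Give each prime $p$ the mass $\log p$. Discard the progressions with
$c_b<1/L$, whose total mass is $O(N/L)$. Discard also the primes outside the
full intervals, and the primes $Wn+b$ with $n\ge(1-\eps)\tN$. By the
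Brun--Titchmarsh inequality for intervals, these have mass $O(\eps N)$. By
the prime number theorem, the points of $A$ with no discarded coordinate
carry at least a proportion $\delta-O(\eps)$ of the product mass of
$\cP_N^d$. They therefore carry at least this proportion of the mass of some
product of $d$ retained progressions. Let $b_1,\dots,b_d$ be the first terms
of these progressions, and let $\tA$ be the corresponding subset of $G^d$.
The functions $\nu_j:=f_{b_j}/c_{b_j}$ have mean $1+O(1/L)$, are at most
$L\log N$, and lie within $L\theta^{1/2}\le\exp(-L^{10})$ of
$\beta_j\lambda_j$ in $U^s(G)$. The lemma follows.
\end{proof}

\end{document}
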